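\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb,stmaryrd,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\fold}[1]{\llbracket #1\rrbracket}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
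\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Absence of an insulating phase for the $\mathrm{O}(1)$ network model\\ with random scattering angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In this paper, we study the Chalker--Coddington network with independent uniform signs on its links, known as the $\mathrm{O}(1)$ model. Chalker, Read, Kagalovsky, Horovitz, Avishai and Ludwig predicted that it has no insulating phase, however weak the tunnelling between plaquettes. We prove this when the scattering angles are independent with an arbitrary positive $C^1$ density, for instance when any given angle is perturbed by an arbitrarily small Gaussian noise. More precisely, on every finite network, the mean Landauer conductance at zero energy is at least a constant times the conductance of the associated network of unit resistors. On a square, the conductance stays away from zero in probability as the size grows. We also bound the fluctuations of zero modes by effective resistances. The proof requires neither weak disorder nor an exactly solvable law.
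\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

\subsection{Network models and the thermal metal}

Quasiparticles in a disordered superconductor without time-reversal or spin-rotation symmetry belong to class D of Altland and Zirnbauer \cite{AZ}. Senthil and Fisher \cite{SF}, Read and Green \cite{RG} and Bocquet, Serban and Zirnbauer \cite{BSZ} predicted that this class has a conducting phase in two dimensions, called the \emph{thermal metal}. This is in contrast with the planar Anderson model, for which localization at every disorder strength has long been expected and has recently been announced in \cite{OA2}. The prediction comes from a perturbative expansion at large conductivity.

The standard lattice setting for such questions is the network of Chalker and Coddington \cite{CC}. A wave travels on the oriented links of a square lattice, picks up a random phase on each link, and is scattered at each node by a rotation of angle $\alpha$. For $\alpha=0$ and $\alpha=\pi/2$, the lattice falls apart into closed plaquettes. With phases in $\mathrm{U}(1)$, the model is expected to be an insulator unless $\alpha=\pi/4$. Asch, Bourget and Joye \cite{ABJ} proved localization near the two extreme angles, see also \cite{JSW} for general graphs. With phases in $\mathrm{SU}(2)$, an exact relation to percolation \cite{GLR,BCC} again gives two insulators separated by a critical point.

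In class D the phases are signs. When these signs are independent, one obtains the \emph{$\mathrm{O}(1)$ model} \cite{BSZ,CRK}. Chalker, Read, Kagalovsky, Horovitz, Avishai and Ludwig \cite{CRK} observed numerically that it shows no localization even for weakly coupled plaquettes, and conjectured that it has only a metallic phase. This goes well beyond the perturbative prediction, because the conductivity at short scales is then very small. It cannot follow from the symmetry class alone either: with suitably correlated signs, the same network has insulating phases \cite{CF,CRK}, and the version describing the random-bond Ising model is argued in \cite{RL} to have no metal at all. We refer to \cite{YBV} for recent simulations of class D networks, motivated by quantum error correction.

Mathematical results on delocalization in finite dimension include those of Germinet, Klein and Schenker \cite{GKS} near Landau levels, of Disertori, Spencer and Zirnbauer \cite{DSZ} for a three-dimensional sigma model, and the absolutely continuous spectrum announced in \cite{OA3} for the Anderson model in dimension $d\geq3$. The first one rests on a jump of the Hall conductance and the other two hold at weak disorder. We are not aware of a rigorous result for the $\mathrm{O}(1)$ model with a general law of the angles.

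We show here that the $\mathrm{O}(1)$ model with uniform signs is never an insulator, provided that the angles have a positive $C^1$ density. This density may be as concentrated as one wishes near $0$. The result is a comparison with Ohm's law, valid on every finite network.

\subsection{The \texorpdfstring{$\mathrm{O}(1)$}{O(1)} network model}

A \emph{network} consists of a finite set $V$ of nodes, each with two incoming and two outgoing ports, and of a partial matching of outgoing ports with incoming ports. A matched pair is an \emph{internal link}, an unmatched incoming port is an \emph{entrance} and an unmatched outgoing port is an \emph{exit}. All three are called \emph{links}. We assume that the internal links make $V$ a connected graph. The network is \emph{open} if it has an entrance and \emph{closed} otherwise.

The nodes carry independent scattering matrices
\begin{equation}\label{eq:node}
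S_v\coloneqq D'_v\Rot(\theta_v)D_v,
\qquad
\Rot(\theta)\coloneqq\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix},
\end{equation}
where $D_v$, $D'_v$ and $\theta_v$ are independent, and $D_v,D'_v$ are uniform among the four diagonal matrices with entries $\pm1$. The two signs at the ends of a link multiply to one uniform sign, so this is the $\mathrm{O}(1)$ model with sign probability $1/2$. The law of $S_v$ is unchanged if $\theta_v$ is replaced with $-\theta_v$ or $\theta_v+\pi$. We may therefore symmetrize $\theta_v$ and reduce it modulo $\pi$. Our only assumption is that it then has a density $p_v$ which, seen as an even $\pi$-periodic function, is $C^1$ and satisfies
\begin{equation}\label{eq:assumption}
p_v\geq1/\kappa\quad\text{and}\quad|p_v'|\leq\kappa,\qquad v\in V,
\end{equation}
for some $\kappa<\infty$. For example, one can take $\theta_v=\alpha+\sigma\xi_v$ with $\xi_v$ standard Gaussian, for any $\alpha\in\R$ and any $\sigma>0$. Throughout the paper, $c$ and $C$ are positive constants that depend only on $\kappa$.

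Let $x=(x_v)_{v\in V}$ and $y=(y_v)_{v\in V}$, with $x_v,y_v\in\R^2$, be the amplitudes at the incoming and outgoing ports. Let $S\coloneqq\bigoplus_vS_v$, and let $P$ be the matrix with entries $0$ and $1$ that carries each matched outgoing port to its incoming port. On an open network, the wave at zero energy with amplitudes $g$ at the entrances is the solution of
\begin{equation}\label{eq:wave}
y=Sx,\qquad x=Py+g.
\end{equation}
It exists and is unique almost surely (Lemma \ref{lem:wellposed}). We write $\psi_e$ for its amplitude on the link $e$, and $o$ for the vector of its amplitudes at the exits. Since $|x|=|y|$, we have $o=\cS g$ for an orthogonal matrix $\cS$.

Suppose that the entrances and exits are shared between a left and a right lead, and that each lead has as many entrances as exits, at least one. The \emph{Landauer conductance} is
\[
G\coloneqq\sum_{e\text{ left entrance}}\ \sum_{f\text{ right exit}}\cS_{fe}^2.
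\]
We compare it with the following electrical network. Its vertices are the links, and each node contributes four unit resistors, joining each of its two incoming links to each of its two outgoing links. Let $\cR(e,f)$ be the effective resistance between two links, and let $\cR$ be the effective resistance between the set of right exits and the set of left exits. Recall that an effective resistance is the minimum of $\sum_aj_a^2$ over the corresponding unit flows $j$, where $a$ runs over the resistors \cite[Chapter 2]{LP}.

\subsection{Conductance and zero modes}

Our first result is a lower bound of Ohmic type, in mean and in probability.

\begin{thm}\label{thm:conductance}
For every network with two leads satisfying \eqref{eq:assumption}, the following holds.
\begin{enumerate}
\item We have $\E[G]\geq c/\cR$.
\item For every $\delta>0$,
\[
\P(G\leq\delta)\leq\frac{C\sqrt{\cR}}{\arsinh(\delta^{-1/2})}.
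\]
\end{enumerate}
\end{thm}

Let us apply it to the Chalker--Coddington cylinder of length $L$ with $M$ channels. The nodes are the points $(i,k)\in\{1,\dots,L\}\times\Z/2M\Z$ with $i+k$ even. The links join diagonal neighbours, and those that reach columns $0$ and $L+1$ form the two leads. The links between heights $k$ and $k+1$ make up a zigzag row, oriented to the right if $k$ is even and to the left if $k$ is odd. Starting from a right exit, one can follow its row back to a left entrance and then use one more resistor to reach a left exit. This gives $M$ disjoint paths of $L+1$ resistors, so that $\cR\leq(L+1)/M$.

\begin{cor}\label{cor:cylinder}
Under \eqref{eq:assumption}, the conductance $G_{L,M}$ of the cylinder satisfies $\E[G_{L,M}]\geq cM/L$ for all $L,M\geq1$. Moreover,
\[
\sup_{L\geq1}\P(G_{L,L}\leq\delta)\leq\frac{C}{\log(1/\delta)},\qquad\delta\in(0,1).
\]
\end{cor}

Thus the two-dimensional conductivity is bounded below uniformly in the size of the sample, for every $\alpha$ and every $\sigma>0$ in the Gaussian example above, and this is not due to rare samples. In an insulator, $G_{L,L}$ would tend to zero. For a $d$-dimensional box with $\cR\leq CL^{2-d}$, Theorem \ref{thm:conductance} gives in the same way a typical conductance of order at least $L^{d-2}$.

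Our second result concerns closed networks. The evolution operator $PS$ is then orthogonal, and a \emph{zero mode} is a nonzero vector $\psi$ with $PS\psi=\psi$.

\begin{thm}\label{thm:mode}
A closed network satisfying \eqref{eq:assumption} has a zero mode with probability $1/2$. Conditionally on this event, the zero mode is almost surely unique up to a scalar and, for all links $e$ and $f$,
\[
\E\left[\left(\log\frac{\psi_e^2}{\psi_f^2}\right)^2\ \middle|\ \text{a zero mode exists}\right]\leq C\,\cR(e,f).
\]
\end{thm}

For the Chalker--Coddington network on a square torus, the resistors form a square grid. Hence $\log|\psi_e/\psi_f|$ is at most of order $\sqrt{\log\ell}$ for links at distance $\ell\geq2$, whereas it would be of order $\ell$ for an exponentially localized state. When resistances are bounded, as in dimension $d\geq3$, the ratios $|\psi_e/\psi_f|$ are tight uniformly in $e$, $f$ and the volume.

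The mechanism behind both theorems is as follows. A node receives a vector of $\R^2$ and changes its direction. The incoming direction depends on the node itself, through all the loops of the network. Nevertheless, we show that the law of the whole wave depends only on the law of the outgoing direction for each \emph{fixed} incoming direction. The coupling between different incoming directions can be chosen freely, as long as the node remains a $1$-Lipschitz map. We use this freedom to hide an independent coin in each node, which makes the nodes nonlinear but does not change the law of the wave. The same can be done for the time-reversed network. The increment of $\log\psi^2$ across a node turns out to be represented by forward coins and backward coins. Summing along a unit flow, independence then produces the effective resistance.

\begin{rem}\label{rem:limits}
We do not prove every part of the prediction in \cite{CRK}. Our constants degenerate as $\sigma\to0$, so an exactly deterministic angle is not covered. Neither are biased signs. Finally, the conductivity is expected to grow like $\log L$ in two dimensions, and we only prove that it stays bounded below.
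\end{rem}

\begin{rem}
The idea of pairing a random medium with its time reversal along a flow of small energy is due to Sabot \cite{S11,S13}, for random walks in Dirichlet environment. There it relies on the fact that the reversed environment is again a product of Dirichlet laws. Dirichlet weights also arise for directed waves with Haar distributed scatterers, see \cite{BHL}. For a general density $p_v$ we have no such product structure, and its role is played by Lemmas \ref{lem:reversal} and \ref{lem:equation}. The treatment of signs in Subsection \ref{sub:replace} is a form of a classical observation on linear complementarity problems and absolute value equations \cite{SW,Rohn}.
\end{rem}

\subsection{Organization of the paper}

In Section \ref{sec:consequences}, we state a covariance inequality and deduce Theorems \ref{thm:conductance} and \ref{thm:mode} from it. This inequality is established in Section \ref{sec:inequality}. Two elementary lemmas are gathered in Appendix \ref{app}.

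\section{From a covariance inequality to delocalization}\label{sec:consequences}

\subsection{Proof of Theorem \ref{thm:conductance}}

Consider an open network and take for $g$ a standard Gaussian vector on the entrances, independent of $S$. Since $\cS$ is orthogonal, $o$ is also a standard Gaussian vector independent of $S$. For a resistor $a$, let $a^-$ be its incoming link and $a^+$ its outgoing link. Given real numbers $j=(j_a)$, we set
\begin{equation}\label{eq:B}
B_j\coloneqq\sum_aj_a\left(\log\psi_{a^-}^2-\log\psi_{a^+}^2\right),
\qquad\|j\|^2\coloneqq\sum_aj_a^2.
\end{equation}
If $j_a$ is viewed as a current from $a^-$ to $a^+$, then $B_j=\sum_e\mu_e\log\psi_e^2$, where $\mu_e$ is the net current leaving the vertex $e$. Both theorems rest on the next inequality.

\begin{prop}\label{prop:key}
Under \eqref{eq:assumption}, we have $B_j\in L^2$ and, for every square integrable function $\Phi$ of the wave,
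\[
\left|\E[\Phi B_j]\right|\leq C\|j\|\left(\E\left[\Var(\Phi\mid g)^{1/2}\right]+\E\left[\Var(\Phi\mid o)^{1/2}\right]\right).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:conductance}]
Let $j$ be the unit current from the right exits to the left exits, so that $\|j\|^2=\cR$. Then
\[
B_j=\sum_{e\text{ exit}}\mu_e\log o_e^2,
\]
where the $\mu_e$ sum to $1$ over the right exits and to $-1$ over the left exits. Each exit meets two resistors and each resistor meets at most one exit, so $\sum_e\mu_e^2\leq2\cR$. The $o_e$ being i.i.d., we get $\E[B_j]=0$ and $\E|B_j|\leq C\sqrt{\cR}$. Let $g_R,o_R\in\R^n$ be the restrictions of $g$ and $o$ to the right lead.

For Part (i), take $\Phi\coloneqq|o_R|^2/2$. A standard Gaussian variable $\xi$ satisfies $\Cov(\xi^2/2,\log\xi^2)=1$, hence $\E[\Phi B_j]=1$. On the other hand, $\Var(\Phi\mid o)=0$ and, by Lemma \ref{lem:gaussian}.(i),
\[
\E[\Var(\Phi\mid g)]\leq\tfrac14\E\left[(|o_R|^2-|g_R|^2)^2\right]=\E[G].
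\]
Proposition \ref{prop:key} and Jensen's inequality give $1\leq C\sqrt{\cR\,\E[G]}$, as required.

For Part (ii), fix $b>0$ and let
\begin{equation}\label{eq:ell}
\ell(z)\coloneqq\e^{nb/2}\exp\left(-\tfrac12(\e^b-1)|z|^2\right),\qquad z\in\R^n,
\end{equation}
be the density of the centered Gaussian law with covariance $\e^{-b}I$ with respect to the standard one. Take $\Phi\coloneqq\min(\ell(g_R),\ell(o_R))$. We have $\Var(\Phi\mid g)^{1/2}\leq\ell(g_R)$ and $\Var(\Phi\mid o)^{1/2}\leq\ell(o_R)$, and both bounds have mean $1$. Therefore $|\E[\Phi B_j]|\leq C\sqrt\cR$. Weighting by $\ell(o_R)$ amounts to multiplying $o_R$ by $\e^{-b/2}$, which lowers $B_j$ by $b$. It follows that
\[
b\,\E[\Phi]\leq|\E[\Phi B_j]|+\E\left[\ell(o_R)|B_j+b|\right]=|\E[\Phi B_j]|+\E|B_j|\leq C\sqrt\cR.
\]
Combining this with Lemma \ref{lem:gaussian}.(ii), we obtain
\[
\E\left[\exp\left(-G\sinh^2(b/2)\right)\right]\leq C\sqrt\cR/b.
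\]
The choice $b=2\arsinh(\delta^{-1/2})$ and Markov's inequality finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mode}}

\begin{proof}
Cut one link of the closed network into an entrance and an exit. The resulting open network is connected, since a directed graph with equal in- and out-degrees has no bridge. Its scattering matrix is a sign $\cS\in\{-1,1\}$. A zero mode of the closed network is exactly a nonzero solution of \eqref{eq:wave} with $o=g$. By Lemma \ref{lem:wellposed}, almost surely, it exists if and only if $\cS=1$, and it is then unique up to a scalar. Flipping the entry of $D'_v$ attached to the exit reverses $\cS$ and changes no other amplitude. Hence $\cS$ is uniform and independent of the moduli of the amplitudes.

Let $j$ be the unit current from $e$ to $f$ in the closed network. The two networks have the same resistors, and the two halves of the cut link carry amplitudes of equal modulus. So $B_j=\log(\psi_e^2/\psi_f^2)$ in the open network, and this variable is independent of $\cS$. Proposition \ref{prop:key} with $\Phi=B_j$ yields $\E[B_j^2]\leq C\|j\|\,\E[B_j^2]^{1/2}$. Since $\|j\|^2=\cR(e,f)$, the theorem follows.
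\end{proof}

\section{The covariance inequality}\label{sec:inequality}

\subsection{Structure of the proof of Proposition \ref{prop:key}}

We reduce the proposition to four lemmas, whose proofs occupy the following subsections.

We first couple every link weakly to a reservoir. Fix $r\in(0,1)$, put $A\coloneqq rP$, and let $\gamma$ be a standard Gaussian vector indexed by all incoming ports and independent of $S$. We replace \eqref{eq:wave} with
\begin{equation}\label{eq:reg}
y=Sx,\qquad
\begin{pmatrix}x\\ \check\gamma\end{pmatrix}
=\begin{pmatrix}A&(I-AA^\T)^{1/2}\\ (I-A^\T A)^{1/2}&-A^\T\end{pmatrix}
\begin{pmatrix}y\\ \gamma\end{pmatrix}.
\end{equation}
The block matrix, which is the Halmos dilation of $A$, is orthogonal. Since $\|A\|<1$, the system has a unique solution, and $|\check\gamma|=|\gamma|$. Thus $\check\gamma$ is standard Gaussian and independent of $S$. Moreover,
\begin{equation}\label{eq:reversed}
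x=S^\T y,\qquad y=A^\T x+(I-A^\T A)^{1/2}\check\gamma.
\end{equation}
This is the same system for the \emph{reversed network}, in which incoming and outgoing ports are exchanged and the source is $\check\gamma$. As $S_v^\T$ has the same law as $S_v$, every statement below also applies to the reversed network.

We will allow the relations $y_w=S_wx_w$ to be replaced with $y_w=N_w(x_w)$, for $1$-Lipschitz maps $N_w\colon\R^2\to\R^2$. The system still has a unique solution, by the contraction principle. Fix $\gamma$, a node $v$ and the maps $N_w$ for $w\neq v$. For each value of $y_v$, the equations other than the one at $v$ determine all the amplitudes. In particular $x_v=\Gamma(y_v)$ for a map $\Gamma$, which we call the \emph{environment} of $v$. It is $r$-Lipschitz. Indeed, the differences between two such solutions satisfy $|\Delta y_w|\leq|\Delta x_w|$ for $w\neq v$ and $|\Delta x|\leq r|\Delta y|$, whence $|\Delta x_v|\leq r|\Delta y_v|$. The actual value of $y_v$ is the fixed point of $N_v\circ\Gamma$.

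Write $u(t)\coloneqq(\cos t,\sin t)$ and $\fold t\coloneqq\operatorname{dist}(t,\pi\Z)$, so that $u(\fold t)=(|\cos t|,|\sin t|)$. A \emph{folded node} is a random map
\[
N(z)=|z|\,D\,u\big(F(\fold{\arg z})\big),\qquad N(0)=0,
\]
where $F$ is a random $1$-Lipschitz map from $[0,\pi/2]$ to itself and $D$ is an independent uniform sign matrix. It preserves norms and does not increase angles, so it is $1$-Lipschitz. A \emph{kernel} is a $C^1$ function $K$ on $\R^2$ which is even and $\pi$-periodic in its first variable, odd in its second variable, and satisfies $K(\varphi,t+\pi)=K(\varphi,t)+2$. Note that $K(\varphi,0)=0$ and $K(\varphi,\pi/2)=1$. A folded node \emph{has kernel} $K$ if $\P(F(\varphi)\leq t)=K(\varphi,t)$ for $\varphi,t\in[0,\pi/2]$. The kernel attached to $p_v$ is
\begin{equation}\label{eq:Kv}
K_v(\varphi,t)\coloneqq\int_{-t}^tp_v(s-\varphi)\diff s,
\qquad\text{for which}\qquad
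(\partial_2\pm\partial_1)K_v(\varphi,t)=2p_v(t\pm\varphi).
\end{equation}

If $\Gamma(0)=0$, then $y_v=0$ whether the node is linear or folded. Otherwise, we consider the solution obtained by imposing the outgoing direction. For $t\in\R$, let $y(t)$ be the fixed point of the contraction $z\mapsto|\Gamma(z)|u(t)$. It is nonzero and continuous in $t$, and we let $\varphi(t)\coloneqq\arg\Gamma(y(t))$ be the corresponding incoming direction. The first lemma says that a node acts on the law of the wave only through its kernel.

\begin{lem}\label{lem:replace}
Let $\Gamma$ be $r$-Lipschitz with $\Gamma(0)\neq0$. Assume either that $N$ is a folded node with kernel $K$, or that $N=S_v$ and $K=K_v$. Then the fixed point $y^*$ of $N\circ\Gamma$ satisfies, for every bounded measurable $f$,
\[
\E[f(y^*)]=\frac14\int_0^{2\pi}f(y(t))\diff\big[K(\varphi(t),t)\big].
\]
\end{lem}

Assume now that all the nodes $w\neq v$ are linear, and fix their matrices. Let $\Sigma$ be the set of solutions $(x,y,\gamma,\check\gamma)$ of \eqref{eq:reg} in which the equation $y_v=S_vx_v$ is weakened to $|x_v|=|y_v|>0$. On $\Sigma$, set $t\coloneqq\arg y_v$ and $\varphi\coloneqq\arg x_v$, modulo $2\pi$. By the construction above, a point of $\Sigma$ is determined by $(\gamma,t)$. By the same construction in the reversed network, it is also determined by $(\check\gamma,\varphi)$.

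\begin{lem}\label{lem:reversal}
The map $(\gamma,t)\mapsto(\check\gamma,\varphi)$ is a diffeomorphism between open sets of full measure. It preserves the product of the standard Gaussian measure and the Lebesgue measure on $\R/2\pi\Z$. Moreover, at each point of $\Sigma$,
\[
\frac{\partial\varphi}{\partial t}\bigg|_{\gamma}=\frac{\partial t}{\partial\varphi}\bigg|_{\check\gamma}\in[-1,1].
\]
\end{lem}

Next, we split the increment of an observable across the node into a forward part and a backward part. For $\varepsilon\in(0,3]$, we say that a $C^1$ function $H$ on $\R^2$ is an \emph{$\varepsilon$-perturbation} if it is $\pi$-periodic in both variables, even in the first one, odd in the second one, and
\begin{equation}\label{eq:perturbation}
-C_0\varepsilon\leq(\partial_2\pm\partial_1)H\leq C_0.
\end{equation}
Here $C_0$ is a constant depending only on $\kappa$, chosen large enough for the following lemma to hold.

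\begin{lem}\label{lem:equation}
Let $h\colon\R\to[0,1]$ be $C^1$, even and $\pi$-periodic, with $h(s)=0$ whenever $\fold s>\varepsilon$. For each $v$, there exist $\varepsilon$-perturbations $H_v$ and $\check H_v$ such that
\begin{equation}\label{eq:equation}
\big(h(t)-h(\varphi)\big)\,\partial_iK_v(\varphi,t)=(\partial_iH_v)(\varphi,t)-(\partial_i\check H_v)(t,\varphi),\qquad i=1,2.
\end{equation}
\end{lem}

Finally, fix a bounded continuous function $\Phi$ of $(x,y)$. We define the \emph{response} of $\Phi$ to a perturbation $H$ at $v$ by
\[
J_v(H;\gamma)\coloneqq\E\left[\frac14\int_0^{2\pi}\Phi(t)\diff\big[H(\varphi(t),t)\big]\right].
\]
The expectation is over $(S_w)_{w\neq v}$, with $\gamma$ fixed, and $\Phi(t)$ is the value of $\Phi$ at the point $(\gamma,t)$ of $\Sigma$. The integral is set to zero if $\Gamma(0)=0$. We write $\check J_v(H;\check\gamma)$ for the response in the reversed network. The last lemma expresses the orthogonality of the responses at different nodes.

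\begin{lem}\label{lem:bessel}
For every family $(H_v)_{v\in V}$ of $\varepsilon$-perturbations,
\[
\sum_{v\in V}J_v(H_v;\gamma)^2\leq C\varepsilon\Var(\Phi\mid\gamma).
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $t_v\coloneqq\arg y_v$ and $\varphi_v\coloneqq\arg x_v$ for the solution of \eqref{eq:reg}, and let $h$, $H_v$ and $\check H_v$ be as in Lemma \ref{lem:equation}. Given $(S_w)_{w\neq v}$, denote by $m$ the measure on $\Sigma$ and by $\tau$ the common slope provided by Lemma \ref{lem:reversal}. By Lemma \ref{lem:replace} and \eqref{eq:equation},
\begin{align*}
\E\big[\Phi\,(h(t_v)-h(\varphi_v))\big]
&=\frac14\E\int_\Sigma\Phi\,\big(h(t)-h(\varphi)\big)\,(\partial_2K_v+\tau\partial_1K_v)(\varphi,t)\diff m\\
&=\frac14\E\int_\Sigma\Phi\,\Big((\partial_2H_v+\tau\partial_1H_v)(\varphi,t)-(\partial_2\check H_v+\tau\partial_1\check H_v)(t,\varphi)\Big)\diff m\\
&=\E[J_v(H_v;\gamma)]-\E[\check J_v(\check H_v;\check\gamma)].
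\end{align*}
In the last line, we used the coordinates $(\gamma,t)$ for the first term and $(\check\gamma,\varphi)$ for the second one. Let $(k_v)$ be real numbers. The Cauchy--Schwarz inequality and Lemma \ref{lem:bessel}, applied to the network and to its reversal, give
\begin{equation}\label{eq:smooth}
\Big|\E\Big[\Phi\sum_vk_v\big(h(t_v)-h(\varphi_v)\big)\Big]\Big|
\leq C\sqrt\varepsilon\,\|k\|\left(\E\big[\Var(\Phi\mid\gamma)^{1/2}\big]+\E\big[\Var(\Phi\mid\check\gamma)^{1/2}\big]\right).
\end{equation}
Since $|\tau|\leq1$, Lemma \ref{lem:replace} and \eqref{eq:Kv} also show that $t_v$ has a density bounded by $\frac12\max p_v\leq C$. The same holds for $\varphi_v$ by reversal, so
\begin{equation}\label{eq:density}
\E[h(t_v)]+\E[h(\varphi_v)]\leq C\varepsilon.
\end{equation}

We now let $r\to1$. By Lemma \ref{lem:wellposed}, the matrix expressing $(x,y)$ in terms of $\gamma$ converges almost surely. The limit is the solution of \eqref{eq:wave}, with $g$ the restriction of $\gamma$ to the entrances, and none of its amplitudes vanishes. Likewise, by \eqref{eq:reversed}, the matrix expressing $(x,y)$ in terms of $\check\gamma$ converges, and the limit depends only on the restriction $o$ of $\check\gamma$ to the exits. By dominated convergence, \eqref{eq:smooth} and \eqref{eq:density} hold for the wave \eqref{eq:wave}, with $g$ and $o$ in place of $\gamma$ and $\check\gamma$.

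It remains to pass from $h$ to the logarithm. Take a smooth function $\zeta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $\lambda\in(0,2]$, the function $h_\lambda(s)\coloneqq\zeta(\lambda^{-1}\sin^2s)$ is allowed in Lemma \ref{lem:equation}, with $\varepsilon=\frac\pi2\sqrt\lambda$. By \eqref{eq:density}, the variables $\log\sin^2t_v$ and $\log\sin^2\varphi_v$ have all their moments. For $z\in(0,1]$, we have
\[
\int_0^2\zeta(z/\lambda)\frac{\diff\lambda}{\lambda}=\int_{z/2}^\infty\zeta(w)\frac{\diff w}{w}=-\log z+\text{const}.
\]
As $|x_v|=|y_v|$, it follows that
\[
\int_0^2\big(h_\lambda(t_v)-h_\lambda(\varphi_v)\big)\frac{\diff\lambda}{\lambda}=\log x_{v,2}^2-\log y_{v,2}^2.
\]
We integrate \eqref{eq:smooth} against $\diff\lambda/\lambda$. Fubini's theorem applies by \eqref{eq:density}, and $\int_0^2\lambda^{-3/4}\diff\lambda$ is finite. This proves the desired inequality when $j$ is supported on the resistors that join the second incoming port of a node to its second outgoing port.

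Exchanging the labels of the two incoming ports of $v$, or those of its two outgoing ports, preserves the form \eqref{eq:node} and replaces $p_v$ with $p_v(\cdot-\pi/2)$. This function is still even and satisfies \eqref{eq:assumption}. The inequality therefore holds for each of the four types of resistors, and we add the four bounds. Lastly, $B_j\in L^2$, so both sides are continuous in $\Phi\in L^2$. The restriction to bounded continuous $\Phi$ is then removed by density.
\end{proof}

\subsection{Replacement of a node}\label{sub:replace}

\begin{proof}[Proof of Lemma \ref{lem:replace}]
We start with a folded node, conditioned on $D=I$. Then $y^*=y(t^*)$ with $t^*\coloneqq\arg y^*\in[0,\pi/2]$. For $t\in[0,\pi/2]$, the vector $y(t)$ is fixed by $N\circ\Gamma$ if and only if the continuous function
\[
t\mapsto F(\fold{\varphi(t)})-t
\]
vanishes at $t$. The vectors $y(t)$ are distinct and the fixed point is unique, so $t^*$ is the only zero of this function. The function is nonnegative at $0$ and nonpositive at $\pi/2$. Hence it is positive before $t^*$ and negative after $t^*$, and
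\[
\P(t^*\leq t)=\P\big(F(\fold{\varphi(t)})\leq t\big)=K(\varphi(t),t),\qquad t\in[0,\pi/2].
\]
Each of the three other values of $D$ gives the same conclusion in another quadrant. For instance, if $D=\operatorname{diag}(1,-1)$, then $y^*=y(-t^*)$ with $\P(t^*\leq t)=K(\varphi(-t),t)=-K(\varphi(-t),-t)$, so $-t^*$ has law $\diff[K(\varphi(t),t)]$ on $[-\pi/2,0]$. The two remaining quadrants follow by a shift of $\pi$. Averaging over $D$ proves the formula for folded nodes.

To treat $N=S_v$, we use the following observation. Let $q\colon\R^2\to\R$ and $\Psi\colon\R\times\R^2\to\R^2$ be such that the four maps
\[
z\mapsto\Psi(\eta\,q(z),z)\qquad\text{and}\qquad z\mapsto\Psi(\eta\,|q(z)|,z),\qquad\eta=\pm1,
\]
are strict contractions. Call their fixed points $z_\eta$ and $z'_\eta$ respectively. We claim that $z_\eta$ and $z'_\eta$ have the same law when $\eta$ is uniform. If $q(z_\eta)=0$ for some $\eta$, then this point is fixed by all four maps, and the claim is clear. Otherwise, $z_\eta=z'_{\iota(\eta)}$ with $\iota(\eta)\coloneqq\eta\operatorname{sgn}q(z_\eta)$. If we had $\iota(1)=\iota(-1)$, we would get $z_1=z_{-1}$ and hence $\iota(1)=-\iota(-1)$, which is absurd. So $\iota$ is a bijection and the claim holds.

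We apply this four times, to the two signs in $D_v$ and then to the two signs in $D'_v$, each time conditionally on the other variables. All the node maps that occur are $1$-Lipschitz, so their compositions with $\Gamma$ are strict contractions. Writing $\operatorname{abs}$ for the coordinatewise absolute value, we find that the law of $y^*$ is unchanged when $S_v$ is replaced with
\[
z\mapsto D'_v\operatorname{abs}\big(\Rot(\theta_v)D_v\operatorname{abs}(z)\big).
\]
This is a folded node, with $F(\varphi)=\fold{\varphi+\theta_v\det D_v}$. Since $p_v$ is even, its kernel is $K_v$, and the first part of the proof applies.
\end{proof}

\subsection{Time reversal at a node}

\begin{proof}[Proof of Lemma \ref{lem:reversal}]
With the matrices $(S_w)_{w\neq v}$ fixed, the map $(y_v,\gamma)\mapsto(x_v,\check\gamma)$ is linear. It is orthogonal, because the block matrix in \eqref{eq:reg} is orthogonal and $|x_w|=|y_w|$ for $w\neq v$. We can thus write
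\[
x_v=Qy_v+W\gamma,\qquad y_v=Q^\T x_v+\check W\check\gamma,
\]
where $\|Q\|\leq r$. The matrices $W$ and $\check W$ have rank two, since $WW^\T=I-QQ^\T$ and $\check W\check W^\T=I-Q^\T Q$. The two parametrizations of $\Sigma$ have the domains $\{W\gamma\neq0\}$ and $\{\check W\check\gamma\neq0\}$, which are open and of full measure.

On $\Sigma$, let $\rho\coloneqq|x_v|=|y_v|$ and
\[
\begin{pmatrix}q_{00}&q_{01}\\ q_{10}&q_{11}\end{pmatrix}
\coloneqq
\begin{pmatrix}\langle u(\varphi),Qu(t)\rangle&\langle u(\varphi),Qu'(t)\rangle\\ \langle u'(\varphi),Qu(t)\rangle&\langle u'(\varphi),Qu'(t)\rangle\end{pmatrix}.
\]
The set $\Sigma$ is cut out by the function $\omega\coloneqq(|y_v|^2-|x_v|^2)/2$. At a point of $\Sigma$, the derivative of $\omega$ in $|y_v|$, at fixed $(\gamma,t)$, is $\rho(1-q_{00})>0$. Its derivative in $|x_v|$, at fixed $(\check\gamma,\varphi)$, is $-\rho(1-q_{00})$. Hence $(\gamma,t,\omega)$ and $(\check\gamma,\varphi,\omega)$ are smooth local coordinates near $\Sigma$ and, at the points of $\Sigma$,
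\[
\diff\gamma\diff y_v=\frac{\diff\gamma\diff t\diff\omega}{1-q_{00}},
\qquad
\diff\check\gamma\diff x_v=\frac{\diff\check\gamma\diff\varphi\diff\omega}{1-q_{00}}.
\]
The left-hand sides agree by orthogonality. So $(\gamma,t)\mapsto(\check\gamma,\varphi)$ is a diffeomorphism whose Jacobian has modulus $1$. Since $|\gamma|=|\check\gamma|$ on $\Sigma$, it also preserves the Gaussian weight.

For the slopes, differentiate $\rho u(\varphi)=\rho Qu(t)+W\gamma$ in $t$, at fixed $\gamma$. Projecting on $u(\varphi)$ and on $u'(\varphi)$ gives $\rho'(1-q_{00})=\rho q_{01}$ and $\rho\varphi'=\rho'q_{10}+\rho q_{11}$. Therefore
\[
\frac{\partial\varphi}{\partial t}\bigg|_\gamma=q_{11}+\frac{q_{10}q_{01}}{1-q_{00}}.
\]
In the reversed network, $Q$ is replaced with $Q^\T$ and $\varphi$ is exchanged with $t$. This only exchanges $q_{01}$ and $q_{10}$, so the two slopes are equal. Finally, $|x_v'|\leq|y_v'|$ reads $\rho'^2+\rho^2\varphi'^2\leq\rho'^2+\rho^2$, that is $|\varphi'|\leq1$.
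\end{proof}

\subsection{Forward and backward perturbations}

\begin{proof}[Proof of Lemma \ref{lem:equation}]
We drop the index $v$ and set $\partial_\pm\coloneqq\partial_2\pm\partial_1$. For a function $f$ on $\R^2$ that is $\pi$-periodic in both variables, let
\[
\overline f(\varphi,t)\coloneqq\frac1\pi\int_0^\pi f(\varphi+s,t+s)\diff s,
\qquad
\mathcal If(\varphi,t)\coloneqq\frac1\pi\int_0^\pi\Big(s-\frac\pi2\Big)f(\varphi+s,t+s)\diff s.
\]
If $f$ is $C^1$, then $\mathcal I$ commutes with its derivatives and an integration by parts gives $\mathcal I\partial_+f=f-\overline f$. We take
\[
f(\varphi,t)\coloneqq2\big(h(t)-h(\varphi)\big)p(t+\varphi),\qquad U\coloneqq\mathcal If.
\]
The crucial point is that $\overline f=0$. Indeed,
\[
\overline f(\varphi,t)=\frac2\pi\int_0^\pi h(s)\big(p(2s+\varphi-t)-p(2s+t-\varphi)\big)\diff s,
\]
and the two terms are exchanged by $s\mapsto-s$, because $h$ and $p$ are even. Hence $\partial_+U=f$. Moreover, $f(-\varphi,-t)=f(\varphi,t)$, and the substitution $s\mapsto\pi-s$ gives $U(-\varphi,-t)=-U(\varphi,t)$. We define
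\[
H(\varphi,t)\coloneqq\frac{U(\varphi,t)+U(-\varphi,t)}2,
\qquad
\check H(t,\varphi)\coloneqq\frac{U(-\varphi,t)-U(\varphi,t)}2.
\]
These functions are $C^1$ and have the required periodicity and parities. By \eqref{eq:Kv}, the identity $\partial_+U=f$ is the sum of the two equations in \eqref{eq:equation}. Its even part in $\varphi$ is the equation with $i=2$, and its odd part is the equation with $i=1$.

We now check \eqref{eq:perturbation}. Let $\Lambda(\varphi,t)\coloneqq h(t)+h(\varphi)$, so that $\overline\Lambda\leq4\varepsilon/\pi$. With $p$ and $p'$ evaluated at $t+\varphi$, we have $\partial_-f=\partial_+(2p\Lambda)-4p'\Lambda$. It follows that
\[
\partial_-U=2p\Lambda-\overline{2p\Lambda}-\mathcal I(4p'\Lambda)=2p(t+\varphi)\big(h(t)+h(\varphi)\big)+O(\varepsilon),
\]
where, here and below, the implied constant depends only on $\kappa$. Combining this with $\partial_+U=f$, we get
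\begin{align*}
(\partial_+H)(\varphi,t)&=h(t)\,\partial_2K(\varphi,t)-h(\varphi)\,\partial_1K(\varphi,t)+O(\varepsilon),\\
(\partial_+\check H)(t,\varphi)&=h(\varphi)\,\partial_2K(\varphi,t)-h(t)\,\partial_1K(\varphi,t)+O(\varepsilon).
\end{align*}
In each line, the first term belongs to $[0,C]$. Since $p$ is even and $\pi$-periodic,
\[
|\partial_1K(\varphi,t)|=|p(t+\varphi)-p(t-\varphi)|\leq2\kappa\min(\fold\varphi,\fold t),
\]
so the second term is $O(\varepsilon)$, by the assumption on the support of $h$. This proves \eqref{eq:perturbation} for $\partial_+$. The bound for $\partial_-$ follows, because $(\partial_-H)(\varphi,t)=(\partial_+H)(-\varphi,t)$, and similarly for $\check H$.
\end{proof}

\subsection{Hiding independent coins in the nodes}

\begin{proof}[Proof of Lemma \ref{lem:bessel}]
First note that any kernel $K$ with $\partial_2K>|\partial_1K|$ is the kernel of a folded node. Indeed, let $X$ be uniform on $[0,1]$ and define $F(\varphi)\in[0,\pi/2]$ by $K(\varphi,F(\varphi))=X$. Then $F(\varphi)$ has the required law, and $|F'|=|\partial_1K|/\partial_2K<1$.

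Set $c_0\coloneqq1/(\kappa C_0)$, and let $(\chi_v)_{v\in V}$ be i.i.d.\ with
\[
\P(\chi_v=c_0/\varepsilon)=\frac{\varepsilon}{1+\varepsilon},
\qquad
\P(\chi_v=-c_0)=\frac1{1+\varepsilon}.
\]
Then $\E[\chi_v]=0$ and $\E[\chi_v^2]=c_0^2/\varepsilon$. By \eqref{eq:assumption}, \eqref{eq:Kv} and \eqref{eq:perturbation}, for both values of $\chi_v$,
\[
(\partial_2\pm\partial_1)(K_v+\chi_vH_v)\geq\frac2\kappa-c_0C_0>0.
\]
We can therefore construct independent pairs $(\chi_v,N_v)$ such that, given $\chi_v$, the map $N_v$ is a folded node with kernel $K_v+\chi_vH_v$. Fix $\gamma$, and let $\widetilde\Phi$ be the value of $\Phi$ at the solution of the system with nodes $(N_v)$.

Since $\chi_v$ is centered, $N_v$ is unconditionally a folded node with kernel $K_v$. By Lemma \ref{lem:replace}, applied conditionally on the other nodes, replacing $N_v$ with $S_v$ does not change the law of $y_v$, and hence that of the whole solution. Doing this at each node in turn, we get $\Var(\widetilde\Phi)=\Var(\Phi\mid\gamma)$.

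To compute $\E[\chi_v\widetilde\Phi]$, we condition on $(\chi_v,N_v)$ and make the same replacement at every node except $v$. We then apply Lemma \ref{lem:replace} at $v$, conditionally on $\chi_v$ and on $(S_w)_{w\neq v}$. Its formula is affine in the kernel, so
\[
\E[\widetilde\Phi\mid\chi_v]=\E[\Phi\mid\gamma]+\chi_vJ_v(H_v;\gamma),
\qquad\text{and thus}\qquad
\E[\chi_v\widetilde\Phi]=\frac{c_0^2}{\varepsilon}J_v(H_v;\gamma).
\]
The variables $\chi_v$ are centered and orthogonal. By Bessel's inequality,
\[
\frac{c_0^2}{\varepsilon}\sum_vJ_v(H_v;\gamma)^2=\sum_v\frac{\E[\chi_v\widetilde\Phi]^2}{\E[\chi_v^2]}\leq\Var(\widetilde\Phi)=\Var(\Phi\mid\gamma),
\]
which is the claim.
\end{proof}

\appendix

\section{Two auxiliary results}\label{app}

The first result ensures that the wave is well defined.

\begin{lem}\label{lem:wellposed}
On an open network, $I-PS$ and $I-SP$ are almost surely invertible. If $g$ is standard Gaussian and independent of $S$, then almost surely no amplitude of the solution of \eqref{eq:wave} vanishes.
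\end{lem}

\begin{proof}
Attach all entrances and exits to one extra vertex. The resulting directed graph is connected and has equal in- and out-degrees, so it has an Euler circuit. This circuit pairs the incoming and outgoing ports of each node. If each $S_v$ is the corresponding permutation matrix, with arbitrary signs, then every link lies on a path from an entrance to an exit. In that case, $PS$ is nilpotent and every amplitude equals a coordinate of $g$ up to sign.

Each connected component of $\mathrm O(2)^V$ contains such a point. So $\det(I-PS)=\det(I-SP)$ and the numerators given by Cramer's rule are real analytic functions of $(S,g)$ that do not vanish identically on any component. Their zero sets are null, and the law of $(S,g)$ is absolutely continuous.
\end{proof}

The second result relates the conductance to the joint law of $g_R$ and $o_R$.

\begin{lem}\label{lem:gaussian}
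Fix the scattering matrix $\cS$ of a network with two leads, and let $g$ be standard Gaussian.
\begin{enumerate}
\item We have $\E[(|o_R|^2-|g_R|^2)^2]=4G$.
\item With $\ell$ as in \eqref{eq:ell}, we have $\E[\min(\ell(g_R),\ell(o_R))]\geq\frac12\exp(-G\sinh^2(b/2))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s_1,\dots,s_n$ be the singular values of the block of $\cS$ from the right entrances to the right exits. The rows of $\cS$ are unit vectors, so $G=\sum_i(1-s_i^2)$. Write $|g_R|^2=\langle g,\Pi g\rangle$ and $|o_R|^2=\langle g,\Pi'g\rangle$, where $\Pi$ and $\Pi'$ are orthogonal projections of rank $n$, with $\tr(\Pi\Pi')=\sum_is_i^2$. The quadratic form $\langle g,(\Pi'-\Pi)g\rangle$ is centered and has variance $2\tr((\Pi'-\Pi)^2)=4G$. This is Part (i).

The covariance matrix of $(g_R,o_R)$ has eigenvalues $1\pm s_i$, and it has the same nonzero eigenvalues as $\Pi+\Pi'$. With $\beta\coloneqq(\e^b-1)/2$, we have $(1+\beta)^2-\beta^2s_i^2=\e^b(1+(1-s_i^2)\sinh^2(b/2))$. Therefore
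\[
\E\left[\sqrt{\ell(g_R)\ell(o_R)}\right]^2=\frac{\e^{nb}}{\det(I+\beta(\Pi+\Pi'))}
=\prod_{i=1}^n\frac1{1+(1-s_i^2)\sinh^2(b/2)}\geq\e^{-G\sinh^2(b/2)}.
\]
By the Cauchy--Schwarz inequality, the left-hand side is at most
\[
\E[\min(\ell(g_R),\ell(o_R))]\ \E[\max(\ell(g_R),\ell(o_R))].
\]
The last factor is at most $2$, and Part (ii) follows.
\end{proof}

\addcontentsline{toc}{section}{References}

\begin{thebibliography}{99}

\bibitem{AZ} A.~Altland and M.~R. Zirnbauer. Nonstandard symmetry classes in mesoscopic normal-superconducting hybrid structures. \emph{Phys. Rev. B}, 55:1142, 1997.

\bibitem{ABJ} J.~Asch, O.~Bourget and A.~Joye. Dynamical localization of the Chalker--Coddington model far from transition. \emph{J. Stat. Phys.}, 147:194--205, 2012.

\bibitem{BHL} G.~Barraquand, A.~K. Hartmann and P.~Le~Doussal. Random walks in Dirichlet random environment in dimension $d+1$. arXiv:2607.20279, 2026.

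\bibitem{BCC} E.~J. Beamond, J.~Cardy and J.~T. Chalker. Quantum and classical localization, the spin quantum Hall effect, and generalizations. \emph{Phys. Rev. B}, 65:214301, 2002.

\bibitem{BSZ} M.~Bocquet, D.~Serban and M.~R. Zirnbauer. Disordered 2d quasiparticles in class D: Dirac fermions with random mass, and dirty superconductors. \emph{Nuclear Phys. B}, 578:628--680, 2000.

\bibitem{CC} J.~T. Chalker and P.~D. Coddington. Percolation, quantum tunnelling and the integer Hall effect. \emph{J. Phys. C}, 21:2665, 1988.

\bibitem{CRK} J.~T. Chalker, N.~Read, V.~Kagalovsky, B.~Horovitz, Y.~Avishai and A.~W.~W. Ludwig. Thermal metal in network models of a disordered two-dimensional superconductor. \emph{Phys. Rev. B}, 65:012506, 2001.

\bibitem{CF} S.~Cho and M.~P.~A. Fisher. Criticality in the two-dimensional random-bond Ising model. \emph{Phys. Rev. B}, 55:1025, 1997.

\bibitem{DSZ} M.~Disertori, T.~Spencer and M.~R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.}, 300:435--486, 2010.

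\bibitem{GKS} F.~Germinet, A.~Klein and J.~H. Schenker. Dynamical delocalization in random Landau Hamiltonians. \emph{Ann. of Math.}, 166:215--244, 2007.

\bibitem{GLR} I.~A. Gruzberg, A.~W.~W. Ludwig and N.~Read. Exact exponents for the spin quantum Hall transition. \emph{Phys. Rev. Lett.}, 82:4524, 1999.

\bibitem{JSW} A.~Joye, A.~Schaefer and S.~Warzel. Dynamical localization for general scattering quantum walks. arXiv:2602.12760, 2026.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{OA3} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math, 2026.

\bibitem{OA2} OpenAI. Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math, 2026.

\bibitem{RG} N.~Read and D.~Green. Paired states of fermions in two dimensions with breaking of parity and time-reversal symmetries and the fractional quantum Hall effect. \emph{Phys. Rev. B}, 61:10267, 2000.

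\bibitem{RL} N.~Read and A.~W.~W. Ludwig. Absence of a metallic phase in random-bond Ising models in two dimensions: applications to disordered superconductors and paired quantum Hall states. \emph{Phys. Rev. B}, 63:024404, 2000.

\bibitem{Rohn} J.~Rohn. Systems of linear interval equations. \emph{Linear Algebra Appl.}, 126:39--78, 1989.

\bibitem{S11} C.~Sabot. Random walks in random Dirichlet environment are transient in dimension $d\geq3$. \emph{Probab. Theory Related Fields}, 151:297--317, 2011.

\bibitem{S13} C.~Sabot. Random Dirichlet environment viewed from the particle in dimension $d\geq3$. \emph{Ann. Probab.}, 41:722--743, 2013.

\bibitem{SF} T.~Senthil and M.~P.~A. Fisher. Quasiparticle localization in superconductors with spin-orbit scattering. \emph{Phys. Rev. B}, 61:9690, 2000.

\bibitem{SW} A.~Stickney and L.~Watson. Digraph models of Bard-type algorithms for the linear complementarity problem. \emph{Math. Oper. Res.}, 3:322--333, 1978.

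\bibitem{YBV} S.~W. Yan, Y.~Bao and S.~Vijay. Non-linear sigma model for the surface code with coherent errors. arXiv:2603.25665, 2026.

\end{thebibliography}

\end{document}
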